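\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\g}{\mathfrak g}
\newcommand{\sm}{\smallsetminus}
\newcommand{\gs}{g_4^{\operatorname{top}}}
\newcommand{\gsh}{g_{\operatorname{sh}}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sign}{sign}

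\begin{document}

\title{Instability of the locally flat genus in knot traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that one stabilisation of a simply connected $4$-manifold can lower the locally flat minimal genus of a homology class from an arbitrarily large value to zero. In particular, there are knots with stabilising number one and arbitrarily large topological slice genus. For each nonzero $n$ with at least two distinct prime factors, we also find $n$-shake slice knots $K$ for which the $n$-shake genus of $K\#K$, or the $(-n)$-shake genus of $K$, is arbitrarily large. For these $n$ this settles two problems raised by Feller, Miller, Nagel, Orson, Powell, and Ray. No assumption is made on the fundamental group of a surface complement. The lower bounds come from an inequality for topological $4$-manifolds, proved by studying the $\SO(3)$ representation variety at a degenerate abelian representation.
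\end{abstract}

\maketitle

\section{Introduction}

\begin{question}
Let $M$ be a compact, simply connected $4$-manifold and let $x\in H_2(M)$. Suppose that $x$ is represented by an embedded sphere in $M\#(S^2\times S^2)$. Must $x$ be represented in $M$ by a locally flat surface of universally bounded genus?
\end{question}

The standard lower bounds on the genus of a locally flat surface compare a signature with a second Betti number. One stabilisation changes such a bound by a bounded amount. This has been studied most closely for the topological slice genus $\gs(K)$ of a knot $K$. The \emph{stabilising number} $\sn(K)$ is the least $k$ such that $K$ bounds a null-homologous locally flat disc in $D^4\#k(S^2\times S^2)$. Conway and Nagel~\cite{CN} proved that $\sn(K)\leq \gs(K)$ when $K$ has trivial Arf invariant. They also showed that the genus bounds from Tristram--Levine signatures~\cite{Tri} and Casson--Gordon invariants~\cite{Gil} have counterparts for $\sn(K)$, and they found knots with $\sn(K)=1$ and $\gs(K)=2$. The $L^2$-signature bounds of Cha~\cite{Cha} likewise estimate a second Betti number. For surfaces whose complement has cyclic fundamental group there are positive results. For instance, McCoy~\cite{McC} proved that twisting a knot any number of times along an unknot with linking number zero changes the algebraic genus by at most one.

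Our main result answers the question in the negative, already for knot traces. Write $X_n(K)$ for the union of $D^4$ and an $n$-framed $2$-handle attached along $K$, and $S^3_n(K)$ for its boundary. The \emph{$n$-shake genus} $\gsh^n(K)$ is the least genus of a locally flat closed connected surface generating $H_2(X_n(K))$. Capping off a slice surface shows that $\gsh^n(K)\leq\gs(K)$.

\begin{theorem}\label{thm:twist}
Let $n\neq0$ have at least two distinct prime factors, and let $m\geq 1$. There exist a smoothly slice knot $J$ and an unknot $c\subset S^3\sm J$ with $\lk(c,J)=0$ such that, for every $k\geq1$, the knot $K_k$ obtained from $J$ by $k$ right-handed full twists along $c$ satisfies
\[
\gs(K_k)\geq\gsh^n(K_k)\geq m.
\]
\end{theorem}

\begin{corollary}\label{cor:stab}
For every $m\geq1$ there is a knot $K$ such that:
\begin{enumerate}[(i)]
\item $\sn(K)=1$ and $\gs(K)\geq m$; and
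\item a generator of $H_2(X_6(K))$ is represented by a smoothly embedded sphere in $X_6(K)\#(S^2\times S^2)$, but by no locally flat surface of genus less than $m$ in $X_6(K)$.
\end{enumerate}
There is also a knot satisfying \textup{(ii)} with $\overline{\CP}{}^2$ in place of $S^2\times S^2$.
\end{corollary}

Consequently, invariants that are bounded in terms of the stabilising number cannot determine the topological slice genus, even up to a multiplicative constant.

\subsection{Shake slice knots}

A knot $K$ is \emph{$n$-shake slice} if $\gsh^n(K)=0$. It is \emph{smoothly $n$-shake slice} if the sphere can be chosen smooth, and \emph{$\Z/n$-shake slice} if it can be chosen so that its complement has abelian fundamental group. Feller, Miller, Nagel, Orson, Powell, and Ray~\cite{FMN} characterised the $\Z/n$-shake slice knots by classical invariants. They deduced that this class is closed under connected sum and does not depend on the sign of $n$. In~\cite[Section~2]{FMN} they left open whether $n$-shake slice knots are closed under connected sum, in either category, and whether $n$-shake slice knots are $(-n)$-shake slice. Both statements fail by an arbitrarily large margin.

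\begin{theorem}\label{thm:shake}
Let $d>0$ have at least two distinct prime factors, let $n$ be a nonzero multiple of $d$, and let $m\geq1$.
\begin{enumerate}[(i)]
\item For every nonzero multiple $n'\neq n$ of $d$, for example $n'=-n$, there is an $n$-shake slice knot $K$ with $\gsh^{n'}(K)\geq m$.
\item There is an $n$-shake slice knot $K$ with $\gsh^n(K\#K)\geq m$.
\end{enumerate}
If $d=6$, then in both parts $K$ can be chosen to be smoothly $n$-shake slice.
\end{theorem}

When $n'$ does not divide $n$, signatures already distinguish $n$-shake sliceness from $n'$-shake sliceness~\cite[Section~2]{FMN}. When $n'$ divides $n$, every $\Z/n$-shake slice knot is $n'$-shake slice. Since shake sliceness is a concordance invariant, taking $n'=-n$ gives the following.

\begin{corollary}
If $n\neq0$ has at least two distinct prime factors, then some $n$-shake slice knot is not topologically concordant to any $\Z/n$-shake slice knot.
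\end{corollary}

We do not settle these problems when $|n|$ is a prime power or $n=0$. In particular, we do not decide whether every $0$-shake slice knot is slice.

\subsection{An inequality for topological $4$-manifolds}

Let $V$ be a connected finite complex and let $\varphi\colon\pi_1(V)\to U(1)$ be a character, with associated local system $\C_\varphi$. For $a\in H^1(V;\C_\varphi)$, let $Q(a)\in H^2(V;\R)$ be the cup square of $a$ for the pairing $(u,v)\mapsto\im(\bar uv)$. It is pulled back from the group cocycle
\[
(g,h)\mapsto\im\big(\overline{a(g)}\,\varphi(g)a(h)\big).
\]
Write $H_2^Q(V)\subset H_2(V;\R)$ for the subspace on which every $Q(a)$ vanishes.

\begin{definition}
We call $V$ \emph{anisotropic} for $\varphi$ if $H^1(V;\R)=0$, the image of $\varphi$ is not contained in $\{\pm1\}$, and $Q(a)\neq0$ whenever $a\neq0$.
\end{definition}

For a $4$-manifold $W$ with a character $\varphi$, write $b^\pm_\varphi(W)$ for the positive and negative indices of the hermitian intersection form on $H_2(W;\C_\varphi)$, and $\sigma_\varphi(W)$ for its signature. We omit $\varphi$ for untwisted real coefficients, and $\chi$ denotes the Euler characteristic.

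\begin{theorem}\label{thm:ineq}
Let $X$ be a closed topological $4$-manifold. Let $F_0,\dots,F_\ell\subset X$ be disjoint, locally flat, closed, connected surfaces with nonzero self-intersections, of which $F_1,\dots,F_\ell$ are spheres, and let $W$ be their exterior. Suppose that $H_1(W)$ is generated by the meridian of $F_0$, and that $\varphi\colon H_1(W)\to U(1)$ sends every meridian to $\omega\neq\pm1$. Let $V\subset W$ be a connected codimension zero submanifold such that:
\begin{enumerate}[(i)]
\item $V$ is anisotropic for $\varphi$; and
\item $H_2^Q(V)$ contains a positive definite subspace of dimension $b^+(W)$.
\end{enumerate}
Then
\[
\chi(W)+\sigma_\varphi(W)\geq2\,b^+_\varphi(V).
\]
\end{theorem}

Condition (ii) is vacuous if $b^+(W)=0$. Each component of $\partial W$ is a circle bundle on whose fibre $\varphi$ is nontrivial, so $H_*(\partial W;\C_\varphi)=0$. By duality,
\begin{equation}\label{eq:index}
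\tfrac12\big(\chi(W)+\sigma_\varphi(W)\big)=b^+_\varphi(W)-\dim_\C H^1(W;\C_\varphi).
\end{equation}
So the theorem improves the evident inequality $b^+_\varphi(W)\geq b^+_\varphi(V)$ by the twisted first Betti number. When the order of $\omega$ is not a prime power, this Betti number is not controlled by the ordinary homology of $W$.

\subsection{Proof outline}

Our examples start from a slice knot whose disc exterior has a definite twisted intersection form at a root of unity. Cha and Livingston~\cite{CL} showed that slice knots can have such nonzero signatures. We add a bounded number of $2$-handles to the disc exterior so that the result is anisotropic (Sections~\ref{sec:knots} and~\ref{sec:cor}). A single relation can make the cup square anisotropic on a space of any dimension, and this is the source of the instability.

The proof of Theorem~\ref{thm:ineq} has three steps.
\begin{enumerate}
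\item The obstruction to extending a truncated deformation of an $\SO(3)$ representation has square zero. On an anisotropic space it also has no $\C_\varphi$ component (Section~\ref{sec:obs}).
\item Hence a component of the representation variety of $W$ can be cut out by few equations. There is one for each positive direction of the intersection form, and those coming from $V$ can be discarded (Section~\ref{sec:eq}).
\item If the inequality failed, a perturbation of these equations would give a closed manifold of positive dimension with a semifree circle action having exactly one fixed point. There is no such action (Section~\ref{sec:proof}).
\end{enumerate}
The last step is the count of reducibles that Fintushel and Stern~\cite{FS} used for smooth orbifolds. The idea of projecting an isotropic obstruction to a positive subbundle comes from the work of Borisov--Joyce~\cite{BJ} and Oh--Thomas~\cite{OT} on Calabi--Yau fourfolds. The cup square as an obstruction to deforming representations appears in Goldman~\cite{Gol}. Our argument is finite dimensional and uses no smooth structure on $W$.

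\subsection*{Conventions}
Knots, surfaces, and $4$-manifolds are compact and oriented. In Sections~\ref{sec:knots} and~\ref{sec:cor} we fix $d>0$ with at least two distinct prime factors, and put $\omega=e^{2\pi i/d}$. There $\varphi$ always denotes the character sending a meridian of the knot to $\omega$.

\section{Slice knots with an axis}\label{sec:knots}

Consider triples $(J,\eta,E)$, where $E$ is the exterior of a smooth slice disc for a knot $J$, and $\eta\subset S^3\sm J$ is an unknot with $\lk(\eta,J)=1$. Write $\mu\in\pi_1(E)$ for a meridian of $J$. Following~\cite{MP}, the triple is \emph{dualisable} if some diffeomorphism $S^3_0(\eta)\to S^1\times S^2$ takes $J$ to $S^1\times\{\mathrm{pt}\}$.

\begin{definition}
The triple $(J,\eta,E)$ is a \emph{block} if there is a conjugate $\mu'$ of $\mu$ such that:
\begin{enumerate}[(a)]
\item $\eta$ is freely homotopic in $E$ to $\mu^2\mu'^{-1}$;
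\item every cocycle $\pi_1(E)\to\C_\varphi$ that vanishes on $\mu$ and $\mu'$ is zero;
\item $H_2(E;\C_\varphi)$ contains a class of nonzero square; and
\item $\eta$ normally generates $\pi_1(E)$.
\end{enumerate}
\end{definition}

Reflecting a block and reversing the orientation of $J$ gives a block with the opposite sign in~(c).

\begin{lemma}
There exists a block.
\end{lemma}

\begin{proof}
Let $f=\sum f_jt^j$ be the $d$th cyclotomic polynomial. Then $f(\omega)=0$, and $f(1)=1$ because $d$ is not a prime power. Take a dotted unlink $J\cup D$ with meridians $\mu$ and $x$. The word $\prod_j\mu^jx^{f_j}\mu^{-j}$ is $x$ times a product of conjugates of $\mu^{\pm1}$. It is therefore represented by a curve $w$ obtained from a meridian of $D$ by band sums with small meridians of $J$. Attach a $2$-handle along $w$, with any framing, to obtain $E$. Since $D\cup w$ is still a Hopf link, the corresponding handles cancel when $J$ is ignored. So $E$ is the exterior of a disc in $D^4$ bounded by the image of $J$.

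Put $\mu'=x\mu x^{-1}$. As $E$ has no $3$-handles, $\pi_1(S^3\sm J)\to\pi_1(E)$ is onto. Choose a curve $\eta$ satisfying (a), and unknot it by crossing changes.

If $a$ is a cocycle with $a(\mu)=0$, then $a(\mu')=(1-\omega)a(x)$. This gives (b). The Fox derivatives of $w$ with respect to $\mu$ and $x$ evaluate under $\varphi$ to $0$ and $f(\omega)=0$, so the $2$-handle is a cycle with $\C_\varphi$ coefficients. Changing the framing by one changes its square by one, so we can arrange (c). Finally, $\pi_1(E)/\nc{\eta}$ is a perfect quotient of the solvable group $\langle\mu,x\mid x\mu x^{-1}=\mu^2\rangle$. This gives (d).
\end{proof}

The next construction is the usual way to obtain knots with a common trace from a knot of unknotting number one; compare~\cite{AJOT,Pic}.

\begin{lemma}\label{lem:820}
If $d=6$, there exists a dualisable block.
\end{lemma}

\begin{proof}
The knot $J=8_{20}$ is ribbon, has unknotting number one, and has Alexander polynomial $(t^2-t+1)^2$~\cite{KI}. Let $E$ be the exterior of a ribbon disc, so that $\pi_1(S^3\sm J)\to\pi_1(E)$ is onto. The unknotting crossing presents $J$ as a band sum of an unknot $U$ and a small meridian $U'$ of $U$, along a band that misses the disc spanned by $U'$. Put $\varepsilon=\lk(U,U')$. Let $\eta$ be a close $0$-framed parallel of $U$, disjoint from the band and oriented so that $\lk(\eta,J)=1$.

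In $S^3_0(\eta)$, the curve $U$ bounds a disc whose interior misses $U'$ and the band. So $J$ is isotopic there to $U'$, which is a meridian of $\eta$. Thus the triple is dualisable. Moreover $\pi_1(E)/\nc\eta$ is a perfect quotient of $\pi_1(S^3_0(\eta)\sm J)\cong\Z$, which gives (d).

Let $\mu$ be a meridian at the foot of the band. Let $\mu'$ be the meridian parallel to $U'$, based along the band. A parallel of $J$ follows $\eta^\varepsilon$ and then runs along the band, round $U'$, and back. Hence $\lambda\mu^k=\eta^\varepsilon\mu'^{\,\varepsilon}$ for some $k$, where $\lambda$ is the longitude. Abelianising gives $k=2\varepsilon$. Since $\lambda$ is trivial in $\pi_1(E)$, we obtain (a).

The relation $\mu=\mu'$ identifies all the meridians at the clasp formed by $U$ and $U'$. The resulting quotient of the knot group does not change when the clasp is undone, so it is cyclic. A cocycle $a$ on the knot group determines a homomorphism $(a,\varphi)$ to $\C\rtimes U(1)$. If $a$ vanishes on $\mu$ and $\mu'$, this homomorphism factors through the cyclic quotient, and so $a=0$. This gives (b).

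It also shows that $H^1(S^3\sm J;\C_\varphi)$ has dimension at most one. As $\omega$ is a root of the Alexander polynomial, the Tristram--Levine form of $J$ at $\omega$ has nullity exactly one. Its size is even, so its signature is odd. That signature equals $\sigma_\varphi(E)$ up to sign~\cite[Proposition~3.5]{CNT}, which gives (c).
\end{proof}

\begin{proposition}\label{prop:chain}
For every $m\geq1$ and either choice of sign, there is a triple $(J_m,\eta,E_m)$ with the following properties, where $\pi=\pi_1(E_m)$.
\begin{enumerate}[(i)]
\item $b^\pm_\varphi(E_m)\geq m$.
\item The curve $\eta$ normally generates $\pi$.
\item There are $g_1,\dots,g_m\in\pi$ such that every cocycle $\pi\to\C_\varphi$ vanishing on $\mu,g_1,\dots,g_m$ is zero.
\item Let $V$ be a connected finite complex with $H^1(V;\R)=0$ and with a character $\varphi$. Let $\pi\to\pi_1(V)$ be a homomorphism that respects $\varphi$ and induces an injection on $H^1(-;\C_\varphi)$. If $\eta$ and $\mu$ have finite order in $\pi_1(V)$, then $V$ is anisotropic.
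\item If $d=6$, the triple is dualisable.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a block $(J,\eta,E)$ with the required sign, dualisable if $d=6$. Regard $J$ as a pattern in the solid torus $S^3\sm\nu\eta$, and let $J_m\subset S^3\sm\nu\eta$ be its $m$-fold untwisted iterate. A slice disc for $J_{i+1}$ is obtained by placing the disc for $J$ in a tubular neighbourhood $D^2\times D^2$ of the disc for $J_i$. The exterior $E_m$ is therefore a union of copies $E^{(1)},\dots,E^{(m)}$ of $E$. Consecutive copies are glued along a solid torus, so as to identify $\eta_{i+1}$ with $\mu_i$. Here subscripts indicate the copy, and with suitable base paths
\[
\eta=\eta_1,\qquad \eta_i=\mu_i^2\mu_i'^{-1},\qquad \eta_{i+1}=\mu_i,\qquad\mu=\mu_m.
\]
Classes supported in different copies are orthogonal, so (c) gives (i). Property (d) gives (ii) by induction on $i$. Property (b) gives (iii), with $g_i=\mu_i'$, by downward induction on $i$.

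For (v), suppose that a diffeomorphism of $S^3_0(\eta)$ takes $J_i$ to $S^1\times\{\mathrm{pt}\}$. After composing with Gluck twists, we may assume that it takes the framed neighbourhood of $J_i$ to the standard solid torus $S^3\sm\nu\eta$. It then takes $J_{i+1}$ to $J$, and (v) follows by induction.

For (iv), give $\mathcal O=\C\times\R\times U(1)$ the group law
\[
(u,z,\alpha)(u',z',\alpha')=\big(u+\alpha u',\,z+z'+\im(\bar u\alpha u'),\,\alpha\alpha'\big).
\]
Conjugating $(0,z,\alpha)$ by $(p,0,1)$ gives $\big((1-\alpha)p,\,z-|p|^2\im\alpha,\,\alpha\big)$. So for $\alpha\neq1$ the function
\[
\zeta(u,z,\alpha)=z+\frac{|u|^2\im\alpha}{|1-\alpha|^2}
\]
is invariant under conjugation, and $(u,z,\alpha)$ is conjugate to $(0,\zeta,\alpha)$. In particular, $\zeta$ vanishes on elements of finite order. If $y=(0,z,\omega)$ and $y'$ is its conjugate by $(p,0,1)$, then
\[
y^2y'^{-1}=\big(\omega^2(1-\bar\omega)p,\,z+|p|^2\im\omega,\,\omega\big),\qquad \zeta(y^2y'^{-1})=z+2|p|^2\im\omega.
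\]
Since $\im\omega>0$, any two conjugate elements $y,y'$ with last coordinate $\omega$ satisfy
\begin{equation}\label{eq:area}
\zeta(y^2y'^{-1})\geq\zeta(y),\quad\text{with equality only if }y=y'.
\end{equation}

Now let $a$ be a cocycle on $\pi_1(V)$ with $Q(a)=0$. By adding a coboundary, arrange that $a(\mu)=0$. Since $H^2(\pi_1(V);\R)\to H^2(V;\R)$ is injective, there is a function $z$ such that $h=(a,z,\varphi)\colon\pi_1(V)\to\mathcal O$ is a homomorphism. By~\eqref{eq:area},
\[
0=\zeta(h(\eta))\geq\zeta(h(\mu_1))\geq\dots\geq\zeta(h(\mu_m))=0.
\]
Hence $a(\mu_i)=a(\mu_i')$ for every $i$. By (b) and downward induction, $a$ vanishes on $\pi$. So its class in $H^1(V;\C_\varphi)$ is zero.
\end{proof}

\section{Consequences of Theorem~\ref{thm:ineq}}\label{sec:cor}

In this section we deduce the remaining results of the introduction from Theorem~\ref{thm:ineq}.

\subsection{A bound on the shake genus}\label{sec:bound}

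Let $J$ be a knot. Let $E$ be any connected smooth $4$-manifold with $\partial E=S^3_0(J)$ such that $H_1(\partial E)\to H_1(E)$ is an isomorphism. Let $\eta_1,\dots,\eta_\ell\subset S^3\sm J$ form an unlink with $\lk(\eta_i,J)=1$, and let $n_1,\dots,n_\ell$ be nonzero multiples of $d$ with nonzero sum $r$. Write $K$ for the knot obtained from $J$ by $n_i$ right-handed full twists along each $\eta_i$.

Form $Z$ from $E$ by attaching a $0$-framed $2$-handle along each $\eta_i$, and an $n_i$-framed $2$-handle along a meridian of each $\eta_i$. On the boundary this performs $-1/n_i$ surgery on $\eta_i$. So $\partial Z=S^3_r(K)$, and the meridians of $J$ and $K$ correspond. The $n_i$-framed handles give disjoint smooth spheres $S_i\subset Z$ with $S_i\cdot S_i=n_i$. Let $V$ be their exterior. It contains a copy of $E$.

\begin{lemma}\label{lem:V}
The manifolds $V$ and $Z$ have the following properties.
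\begin{enumerate}[(i)]
\item $\pi_1(V)=\pi_1(E)/\nc{\eta_1^{n_1},\dots,\eta_\ell^{n_\ell}}$, and $\eta_i$ is a meridian of the suitably oriented sphere $S_i$.
\item The real intersection form of $V$ is the orthogonal sum of that of $E$ and the form $-\sum x_i^2/n_i$ on $\{x\in\R^\ell\mid\sum x_i=0\}$.
\item $\chi(V)=\chi(E)$ and $\sigma(Z)=\sigma(E)+\sign r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Attaching the $n_i$-framed handle and removing $S_i$ adds a free factor $\Z/n_i$ to the fundamental group, generated by a meridian of $S_i$. The $0$-framed handle identifies this generator with $\eta_i^{\pm1}$. This proves (i).

If $\sum x_i=0$, then $\sum x_i\eta_i$ bounds a real chain in $S^3\sm J$. Cap it off with cores of the $0$-framed handles to obtain a class $y_x$. These classes, the $[S_i]$, and $H_2(E;\R)$ give a direct sum decomposition of $H_2(Z;\R)$. The $y_x$ are orthogonal to each other and to $H_2(E;\R)$, and $y_x\cdot S_i=\pm x_i$. The orthogonal complement of the $[S_i]$ is $H_2(V;\R)$, and projecting $y_x$ to it gives (ii).

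We added $2\ell$ two-handles and removed $\ell$ spheres, so $\chi(V)=\chi(E)$. For the form $\sum x_i^2/n_i$ on $\R^\ell$, the hyperplane $\sum x_i=0$ is orthogonal to the vector $(n_1,\dots,n_\ell)$, whose square is $r$. So the second form in (ii) has signature $\sign r-\sum\sign n_i$. Adding the contribution of the spheres gives (iii).
\end{proof}

By (i), $H^1(V;\R)=0$ and $\varphi$ extends over $V$.

\begin{proposition}\label{prop:bound}
Fix a sign $\pm$. Suppose that $V$ is anisotropic, and that $H_2^Q(V)$ contains a $\pm$-definite subspace of dimension $b^\pm(V)$. Then
\[
2\gsh^r(K)+\chi(E)\pm\sigma(E)\geq2\,b^\pm_\varphi(E).
\]
\end{proposition}

\begin{proof}
Let $F\subset X_r(K)$ be a locally flat surface of genus $g$ generating the second homology, and let $X_F$ be its exterior. Then $\chi(X_F)=2g$. The intersection form of $X_F$ is zero, because its classes are orthogonal to $F$. The group $H_1(X_F)\cong\Z/r$ is generated by a meridian of $F$, which for one orientation of $F$ is homologous to the meridian of $K$.

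Put $X=Z\cup-X_r(K)$, and let $W=V\cup-X_F$ be the exterior of $F,S_1,\dots,S_\ell$. Then $H_1(W)$ is generated by the meridian of $F$, and $\varphi$ extends to $W$, sending every meridian to $\omega$. The gluing is along a rational homology sphere, so $b^\pm(W)=b^\pm(V)$. Also $\chi(W)=\chi(E)+2g$ and $\sigma(X)=\sigma(E)$.

The $G$-signature formula~\cite[Lemma~2.1]{CG}, which holds for locally flat surfaces~\cite[Chapter~14B]{Wall}, says that $\sigma(X)-\sigma_\varphi(W)$ is $2(d-1)/d^2$ times the sum of the self-intersections of the surfaces. That sum is $-r+\sum n_i=0$, so $\sigma_\varphi(W)=\sigma(E)$. Now apply Theorem~\ref{thm:ineq} to $\pm X$, and use $b^\pm_\varphi(V)\geq b^\pm_\varphi(E)$.
\end{proof}

\subsection{Null-homologous twists}

\begin{proof}[Proof of Theorem~\ref{thm:twist}]
Take $d=|n|$, take $(J_m,\eta,E_m)$ with $b^+_\varphi(E_m)\geq m$, and put $J=J_m$. Let $c\subset S^3\sm J$ be a curve representing $\eta\mu^{-1}$, made unknotted by crossing changes. Then $\lk(c,J)=0$. Form $E$ from $E_m$ by attaching $(-1)$-framed $2$-handles along $k$ unlinked parallel copies of $c$. Its boundary is $S^3_0(K_k)$, and its intersection form is negative definite of rank $k$. Thus $\chi(E)+\sigma(E)=0$, while $b^+_\varphi(E)\geq m$.

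Apply the construction of Section~\ref{sec:bound} to $E$ and $K_k$, with $\ell=1$, with $\eta_1$ a meridian of $K_k$, and with $n_1=n$. Twisting along a meridian does not change the knot. By Lemma~\ref{lem:V}, we have $b^+(V)=0$ and $\pi_1(V)=\pi_1(E_m)/\nc{\eta\mu^{-1},\mu^n}$. So $V$ is anisotropic by Proposition~\ref{prop:chain}(iv). Proposition~\ref{prop:bound} gives $\gsh^n(K_k)\geq m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stab}]
Take $n=6$ in Theorem~\ref{thm:twist}. Attach $2$-handles to $D^4$ along $c$ with framing $0$, and along a meridian of $c$ with framing $2$. The result is $D^4\#(S^2\times S^2)$, and in its boundary $J$ becomes $K_2$. The slice disc for $J$ is a smooth disc bounded by $K_2$, and it is null-homologous because $\lk(c,J)=0$. So $K=K_2$ satisfies (i). Capping off this disc with the core of the $2$-handle of the trace gives (ii). For $\overline{\CP}{}^2$, use one $(-1)$-framed handle along $c$ and the knot $K_1$.
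\end{proof}

\subsection{Changes of framing and connected sums}

\begin{lemma}\label{lem:shake}
Let $n$ be a nonzero multiple of $d$, and let $(J_m,\eta,E_m)$ be as in Proposition~\ref{prop:chain}. The knot $K$ obtained from $J_m$ by $n$ right-handed full twists along $\eta$ is $n$-shake slice. If the triple is dualisable, then $K$ is smoothly $n$-shake slice.
\end{lemma}

The relation between twisted patterns and shake slice knots is developed in~\cite{CR}.

\begin{proof}
Build $Z$ from $E_m$ with $\ell=1$, $\eta_1=\eta$, and $n_1=n$. It is simply connected by Proposition~\ref{prop:chain}(ii), and $H_2(Z)$ is generated by the sphere $S_1$ of square $n$. The cocore of the $n$-framed handle generates $H_2(Z,\partial Z)$, and its boundary is homologous in $\partial Z$ to a meridian of $K$, up to sign.

We use the following case of Boyer's theorem~\cite{Boy}; see also~\cite[Section~7]{FMN}. Two smooth simply connected $4$-manifolds with the same boundary $Y$ and with intersection form $[n]$, $n\neq0$, are homeomorphic if generators of their relative second homology groups have the same image in $H_1(Y)$. So $Z$ is homeomorphic to $X_n(K)$, and $K$ is $n$-shake slice.

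Now suppose that the triple is dualisable. For $j\in\Z$, let $H_j$ be the handlebody given by a dot on $\eta$, a $0$-framed $2$-handle on $J_m$, and a $j$-framed $2$-handle on a meridian of $\eta$. Cancelling the $1$-handle against the meridian shows that $H_n\cong X_n(K)$ and $H_0\cong X_0(J_m)$. By dualisability we may instead cancel it against $J_m$. This gives $H_j\cong X_j(J^*)$ for a knot $J^*$ independent of $j$, the framing being determined by the intersection form. A knot is smoothly slice if and only if its $0$-trace embeds smoothly in $S^4$; see~\cite{MP}. So $J^*$ is smoothly slice, and $X_n(K)\cong X_n(J^*)$ contains a smooth generating sphere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shake}]
In both parts $K$ is the knot of Lemma~\ref{lem:shake}, for a suitable sign in Proposition~\ref{prop:chain}. It remains to prove the genus bounds.

(i) Apply the construction of Section~\ref{sec:bound} to $E_m$ with $\ell=2$. Take $\eta_1=\eta$, take $\eta_2$ to be a small meridian of $J_m$, and take $(n_1,n_2)=(n,n'-n)$. Then $\partial Z=S^3_{n'}(K)$. The intersection form of $V$ has rank one, with value $-n'/\big(n(n'-n)\big)$. Choose the sign so that $b^\pm(V)=0$, and choose the triple with $b^\pm_\varphi(E_m)\geq m$. By Proposition~\ref{prop:chain}(iv), $V$ is anisotropic. Since $\chi(E_m)=\sigma(E_m)=0$, Proposition~\ref{prop:bound} gives $\gsh^{n'}(K)\geq m$.

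(ii) By taking mirror images we may assume that $n>0$. Choose the triple with $b^-_\varphi(E_m)\geq m$, and write $\pi=\pi_1(E_m)$. The boundary sum of two copies of the slice disc is a slice disc for $J_m\#J_m$, with group $\pi*_{\langle\mu\rangle}\pi$. Perform surgery on $m$ circles in its exterior so as to identify the two copies of each element $g_i$ from Proposition~\ref{prop:chain}(iii). Call the result $E$. The circles are null-homologous and $2$-cycles can be moved off them, so
\[
H_1(E)\cong\Z,\qquad\chi(E)=2m,\qquad\sigma(E)=0,\qquad b^-_\varphi(E)\geq2m.
\]
There is a fold map $\pi_1(E)\to\pi$ that is the identity on both copies of $\pi$. By Proposition~\ref{prop:chain}(iii), a cocycle on $\pi_1(E)$ has the same restriction to both copies. So every cocycle is pulled back by the fold map.

Apply the construction of Section~\ref{sec:bound} to $E$ with $\ell=3$. Take $\eta_1,\eta_2$ to be the two copies of $\eta$, take $\eta_3$ to be a small meridian, and take $(n_1,n_2,n_3)=(n,n,-n)$. Then $\partial Z=S^3_n(K\#K)$. The first copy of $\pi$ detects $H^1(V;\C_\varphi)$, so $V$ is anisotropic by Proposition~\ref{prop:chain}(iv).

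By Lemma~\ref{lem:V}, the intersection form of $V$ is the sum of that of $E$ and the hyperbolic form $2x_1x_2/n$. The line $x_3=0$, on which $x_2=-x_1$, is negative. Let $V'\subset V$ be the manifold constructed using only $\eta_1$ and $\eta_2$. Then the image of $H_2(V';\R)$ contains a negative definite subspace of dimension $b^-(V)$.

We claim that this image lies in $H_2^Q(V)$. The fold map induces a homomorphism $\pi_1(V')\to\pi/\nc{\eta^n}$, and the restriction to $V'$ of any $a\in H^1(V;\C_\varphi)$ is pulled back along it. By the case $\ell=1$ of Lemma~\ref{lem:V}, the group $\pi/\nc{\eta^n}$ is the fundamental group of a manifold with $b_2=0$. So its second real cohomology vanishes, and $Q(a)$ is zero on $V'$, as claimed.

Proposition~\ref{prop:bound} now gives $2\gsh^n(K\#K)+2m\geq4m$.
\end{proof}

\section{Obstructions to deforming representations}\label{sec:obs}

The rest of the paper proves Theorem~\ref{thm:ineq}. Let $G=\SO(3)$, and identify $U(1)$ with the subgroup $T$ of rotations about a fixed axis. As a representation of $T$, the Lie algebra is $\g=\R\oplus\C$. The bracket of $u,v\in\C$ is $\im(\bar uv)\in\R$. Write $\langle-,-\rangle$ for the invariant inner product, and $\g_\rho$ for the adjoint local system of a representation $\rho$. For a character $\varphi$ we have $\g_\varphi=\R\oplus\C_\varphi$.

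For $\nu\geq1$ let $G_\nu=\SO(3;\R[t]/t^\nu)$. Then $G_\nu=N_\nu\rtimes G$, where $N_\nu$ is the simply connected nilpotent Lie group with Lie algebra $\mathfrak n_\nu=t\g[t]/t^\nu\g[t]$. There is an extension
\[
1\to\g\to G_{\nu+1}\to G_\nu\to1,
\]
in which $x\in\g$ maps to $1+t^\nu x$. Let $o_\nu\in H^2(G_\nu;\g)$ be its class in the cohomology of the underlying discrete group.

\begin{lemma}\label{lem:square}
The square $\langle o_\nu\cup o_\nu\rangle\in H^4(G_\nu;\R)$ is zero.
\end{lemma}

\begin{proof}
The extension has a smooth set-theoretic section, so it suffices to work in smooth group cohomology. Since $G$ is compact, restriction to $N_\nu$ is injective on smooth cohomology. The van Est isomorphism~\cite{vE} identifies the smooth cohomology ring of $N_\nu$ with the Lie algebra cohomology ring $H^*(\mathfrak n_\nu)$. It takes the class of a central extension to the class of the corresponding extension of Lie algebras.

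Let $a_i\colon\mathfrak n_\nu\to\g$ be the coefficient of $t^i$. In $\Lambda^*\mathfrak n_\nu^*\otimes\g[t]$, put $a=\sum_{i=1}^{\nu-1}t^ia_i$ and $\Omega=da+\frac12[a,a]$. The Maurer--Cartan equation says that $\Omega=t^\nu\Omega_\nu+O(t^{\nu+1})$. Here $\Omega_\nu(x,y)$ is the coefficient of $t^\nu$ in $[a(x),a(y)]$, so $\Omega_\nu$ is the cocycle of the extension $\mathfrak n_{\nu+1}\to\mathfrak n_\nu$. The coefficient of $t^{2\nu}$ in the Chern--Simons identity
\[
\langle\Omega\wedge\Omega\rangle=d\big(\langle a\wedge da\rangle+\tfrac13\langle a\wedge[a,a]\rangle\big)
\]
shows that $\langle\Omega_\nu\wedge\Omega_\nu\rangle$ is exact.
\end{proof}

\begin{lemma}\label{lem:aniso}
Let $V$ be anisotropic for $\varphi$.
\begin{enumerate}[(i)]
\item If $\rho\colon\pi_1(V)\to G_\nu$ reduces to $\varphi$ modulo $t$, then $\rho^*o_\nu\in H^2(V;\R)\oplus H^2(V;\C_\varphi)$ is a real multiple of $Q(a)$, for some $a\in H^1(V;\C_\varphi)$.
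\item The conjugacy class of $\varphi$ is open and closed in $\operatorname{Hom}(\pi_1(V),G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Conjugation by $N_\nu$ does not change $\rho^*o_\nu$. Conjugate so that $\rho\equiv\varphi$ modulo $t^k$, with $k\leq\nu$ as large as possible. If $k=\nu$, then $\rho^*o_\nu=0$. Otherwise write $\rho(g)=\exp(x(g))\varphi(g)$, with $x=\sum_{i=k}^{\nu-1}t^ix_i$. By the Baker--Campbell--Hausdorff formula,
\[
x(gh)\equiv x(g)+g\cdot x(h)+\tfrac12t^{2k}\big[x_k(g),g\cdot x_k(h)\big]\pmod{t^{\min(\nu,2k+1)}},
\]
where $g$ acts through $\varphi$. So $x_k$ is a cocycle. It takes values in $\C$ because $H^1(V;\R)=0$, and its class $a$ is nonzero by the maximality of $k$.

If $2k<\nu$, the coefficient of $t^{2k}$ shows that $Q(a)=0$, contrary to anisotropy. Hence $2k\geq\nu$. The expression $\exp(x(g))\varphi(g)$ also defines a set-theoretic lift of $\rho$ to $G_{\nu+1}$. This lift is a homomorphism if $2k>\nu$. If $2k=\nu$, its failure to be one is the cocycle $\frac12[x_k(g),g\cdot x_k(h)]$, which represents $\frac12Q(a)$.

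(ii) The conjugacy class is compact. If it were not open, the curve selection lemma~\cite[Proposition~8.1.13]{BCR} would give an analytic arc of representations $\rho_t$ with $\rho_0=\varphi$, lying outside the conjugacy class for $t>0$. Apply the proof of (i) to the Taylor expansion of $\rho_t$ modulo $t^\nu$. The inequality $2k\geq\nu$ shows that the squared distance from $\rho_t$ to the conjugacy class is $O(t^\nu)$. This holds for all $\nu$, and the squared distance is analytic for small $t$. So it vanishes, which is a contradiction.
\end{proof}

\section{Setting up the equations}\label{sec:eq}

Assume the hypotheses of Theorem~\ref{thm:ineq}. Let $g$ be the genus of $F_0$, and let $\partial_iW$ be the circle bundle over $F_i$. Since $F_0\cdot F_0\neq0$, the group $H_1(W)$ is finite and $b_1(\partial_0W)=2g$. The other boundary components are lens spaces.

\subsection{The representation variety}

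Choose a finite CW pair $(A,L)$ homotopy equivalent to $(W,\partial W)$. We may assume that each component $L_i\simeq\partial_iW$ has one vertex, that $A$ has no other vertices, and that the $2$-cells are attached along edge paths. Fix a maximal tree, which has $\ell$ edges. Let $N$ be the number of edges that lie neither in the tree nor in $L$.

Let $\mathcal J_0$ be the space of homomorphisms $\pi_1(L_0)\to T$ that send the fibre to $\omega$. It is a torus of dimension $2g$. For $i\geq1$ let $\mathcal J_i\cong G/T$ be the conjugacy class of the restriction of $\varphi$ to $\pi_1(L_i)$. A point of
\[
\mathcal M=\mathcal J_0\times\mathcal J_1\times\dots\times\mathcal J_\ell\times G^N
\]
labels every oriented edge of $A$ by an element of $G$, the edges of the tree being labelled by $1$. The circle $T$ acts on $\mathcal M$ by conjugation. It fixes $\varphi$, and the tangent space there is
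\begin{equation}\label{eq:tangent}
\R^{N+2g}\oplus\C^{N+\ell}.
\end{equation}

For $x\in\mathcal M$ and a $2$-cell $\sigma$, let $r_\sigma(x)\in G$ be the product of the labels round $\partial\sigma$. It equals $1$ if $\sigma\subset L$. The points where every $r_\sigma$ equals $1$ are representations of $\pi_1(W)$, and they form a compact real algebraic set. Let $\mathcal R$ be the connected component of $\varphi$ in this set.

\begin{lemma}\label{lem:free}
The circle $T$ acts freely on $\mathcal R\sm\{\varphi\}$.
\end{lemma}

\begin{proof}
If a nontrivial element of $T$ fixes $\rho\in\mathcal R$, then $\rho$ takes values in the normaliser $O(2)$ of $T$. The meridian of $F_0$ generates $H_1(W)$ and is sent to $\omega\in T$. So the composite to $O(2)/T$ is trivial. Then $\rho$ takes values in $T$, and therefore equals $\varphi$.
\end{proof}

Let $C^j$ be the sum of one copy of $\g$ for each $j$-cell of $A$ that is not in $L$. For $\rho\in\mathcal R$ these spaces form the cochain complex $C^*(A,L;\g_\rho)$, whose coboundary $\delta_\rho$ depends continuously on $\rho$. Note that $C^0=0$ and $C^1=\g^{N+\ell}$. Define an equivariant polynomial map
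\[
s\colon\mathcal M\to C^2,\qquad s(x)_\sigma=\tfrac12\big(r_\sigma(x)-r_\sigma(x)^{-1}\big).
\]
In a neighbourhood of $\mathcal R$, its zero set is $\mathcal R$. We call $c\in C^2$ a \emph{limit direction} at $\rho\in\mathcal R$ if $c=\lim s(x_j)/|s(x_j)|$ for some sequence $x_j\to\rho$ with $s(x_j)\neq0$.

\subsection{Limit directions}

Choose a positive definite subspace $P_\R\subset H_2^Q(V)$ of dimension $b^+(W)$, and a positive definite complex subspace $P_\C\subset H_2(V;\C_\varphi)$ of dimension $b^+_\varphi(V)$. Then $P=P_\R\oplus P_\C$ is a $T$-invariant subspace of $H_2(V;\g_\varphi)$.

Since $\mathcal R$ is connected, Lemma~\ref{lem:aniso}(ii) shows that each $\rho\in\mathcal R$ restricts on $\pi_1(V)$ to $\gamma\varphi\gamma^{-1}$ for some $\gamma\in G$. The centraliser of $\varphi(\pi_1(V))$ is $T$, so the coset $\gamma T$ is unique and depends continuously on $\rho$. Let $P_\rho\subset H_2(W;\g_\rho)$ be the image of $\gamma P$. It is positive definite and has the same dimension as $P$.

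\begin{proposition}\label{prop:limit}
A limit direction $c$ at $\rho$ is a cocycle for $\delta_\rho$. Its class in $H^2(W,\partial W;\g_\rho)$ has square zero and vanishes on $P_\rho$.
\end{proposition}

\begin{proof}
Apply the curve selection lemma to the graph of $s/|s|$, which is semialgebraic. We obtain an analytic arc $x(t)$ in $\mathcal M$ with $x(0)=\rho$ and
\[
r_\sigma(x(t))=1+\kappa t^\nu c_\sigma+O(t^{\nu+1})
\]
for some $\kappa>0$ and $\nu\geq1$. The Taylor expansion of $x(t)$ modulo $t^\nu$ is therefore a homomorphism $\rho_\nu\colon\pi_1(W)\to G_\nu$. The expansion modulo $t^{\nu+1}$ lifts it to $G_{\nu+1}$ over the $1$-skeleton, with obstruction cocycle $\kappa c$. So $c$ is a cocycle, and its image in $H^2(W;\g_\rho)$ is a nonzero multiple of $\rho_\nu^*o_\nu$. By Lemma~\ref{lem:aniso}(i), its restriction to $V$ is a multiple of some $\gamma Q(a)$. Hence it vanishes on $P_\rho$.

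To compute the square, we cap off the boundary. On $\pi_1(\partial_iW)$, the arc $x(t)$ consists of representations with abelian image. So the restriction of $\rho_\nu$ factors as
\[
\pi_1(\partial_iW)\to\Gamma_i\to G_{\nu+1}\to G_\nu,\qquad\Gamma_i=H_1(\partial_iW).
\]
The class of $\partial_iW$ in $\Omega_3(B\Gamma_i)\cong H_3(\Gamma_i)$ is torsion. For $i\geq1$ this holds because $\Gamma_i$ is finite. For $i=0$ it holds because the map to the classifying space of $\Gamma_0/\text{torsion}$ factors through the surface $F_0$. So for some $k\geq1$ and every $i$, the union of $k$ copies of $\partial_iW$ bounds a $4$-manifold $Y_i$ over $B\Gamma_i$.

Glue $Y=\bigsqcup Y_i$ to $k$ copies of $W$ to obtain a closed manifold $\widehat W$ with a map to $BG_\nu$. The pullback of $o_\nu$ vanishes on $Y$, where the map lifts to $BG_{\nu+1}$. So it comes from a class
\[
(c_1,\dots,c_k)\in H^2(\widehat W,Y;\g)\cong H^2(W,\partial W;\g_\rho)^k.
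\]
Each $c_j$ has image $\rho_\nu^*o_\nu$ in $H^2(W;\g_\rho)$, and the square of a relative class depends only on its absolute image. Lemma~\ref{lem:square} now gives $0=\sum c_j^2=k\kappa^2[c]^2$.
\end{proof}

\subsection{Discarding equations}

The cohomology of $\g_\rho$ may jump as $\rho$ varies, so we work with cochains. For quadratic forms $q$ and $p$ on a Euclidean space, with $p\geq0$, let $e(q,p)$ be the largest dimension of a subspace of $\ker p$ on which $q\geq0$.

\begin{lemma}\label{lem:linear}
Let $q_\rho$ and $p_\rho\geq0$ be continuous families of quadratic forms on a Euclidean space $C$, parametrised by a compact space. Then $e(q_\rho,p_\rho)$ is upper semicontinuous. If it has constant value $e$, then there is a $\lambda>0$ such that $q_\rho-\lambda p_\rho$ has exactly $\dim C-e$ negative eigenvalues for every $\rho$.
\end{lemma}

\begin{proof}
Let $n_\lambda(\rho)$ be the number of negative eigenvalues of $q_\rho-\lambda p_\rho$. It is lower semicontinuous in $\rho$, nondecreasing in $\lambda$, and at most $\dim C-e(q_\rho,p_\rho)$. For fixed $\rho$, take the sum of a complement of $\ker p_\rho$ and a maximal subspace of $\ker p_\rho$ on which $q_\rho$ is negative definite. For large $\lambda$ the form $q_\rho-\lambda p_\rho$ is negative definite on this sum, so $n_\lambda(\rho)$ attains its upper bound. The first claim follows, and the second follows by compactness.
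\end{proof}

\begin{proposition}\label{prop:bundle}
Put $k=b^+_\varphi(V)-\frac12\big(\chi(W)+\sigma_\varphi(W)\big)$. There are an invariant open neighbourhood $\mathcal U$ of $\mathcal R$ and a smooth equivariant subbundle $\mathcal N\subset\mathcal U\times C^2$ such that:
\begin{enumerate}[(i)]
\item for $\rho\in\mathcal R$, the fibre $\mathcal N_\rho$ contains no limit direction at $\rho$; and
\item $C^2/\mathcal N_\varphi\cong\R^{N+2g}\oplus\C^{N+\ell-k}$ as a representation of $T$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a cellular diagonal approximation and a fundamental cycle of $(A,L)$. Evaluating $\langle c\cup c\rangle$ on this cycle gives a continuous equivariant family of quadratic forms $q_\rho$ on $C^2$. On cocycles, $q_\rho$ induces the intersection form of $H^2(W,\partial W;\g_\rho)$.

Put $e^\pm(\rho)=e(\pm q_\rho,|\delta_\rho(-)|^2)$. We first show that these functions are constant. Write $h^j$ for real Betti numbers with coefficients in $\g_\rho$. Let $b^\pm_\rho$ and $z_\rho$ be the indices and the nullity of the intersection form. The $2$-coboundaries form a space of dimension $\dim C^1-h^1(W,\partial W)$, so
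\begin{equation}\label{eq:e}
e^\pm(\rho)=\dim C^1-h^1(W,\partial W)+z_\rho+b^\pm_\rho.
\end{equation}
The radical of the form is the kernel of $H^2(W,\partial W;\g_\rho)\to H^2(W;\g_\rho)$. The long exact sequence of the pair gives
\[
z_\rho=h^1(\partial W)-h^1(W)+h^1(W,\partial W)-h^0(\partial W)+h^0(W).
\]
By duality, $h^1(W,\partial W)=h^3(W)$ and $z_\rho+b^+_\rho+b^-_\rho=h^2(W)$. Therefore
\[
e^+(\rho)+e^-(\rho)=2\dim C^1+3\chi(W)+h^1(\partial W)-h^0(\partial W).
\]
On each boundary component, $\g_\rho$ is the sum of $\R$ and a complex line on which the fibre acts nontrivially. So $h^j(\partial W)=b_j(\partial W)$, and $e^++e^-$ is constant. Both terms are upper semicontinuous by Lemma~\ref{lem:linear}. Since $\mathcal R$ is connected, both are constant.

Next we take $V$ into account. Represent the classes in $P$ by cycles in $V$, linearly and $T$-equivariantly. Given $\rho$, translate these cycles by $\gamma$ and push them into $A$. Evaluation on them defines a linear map $\operatorname{ev}_\rho\colon C^2\to P^*$, well defined up to the action of $T$ on $P^*$. Using an invariant norm on $P^*$, we obtain a continuous equivariant family of forms
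\[
p_\rho(c)=|\delta_\rho c|^2+|\operatorname{ev}_\rho(c)|^2.
\]
The kernel of $p_\rho$ consists of the cocycles orthogonal to the Poincar\'e dual of $P_\rho$. Since $P_\rho$ is positive definite, $e(q_\rho,p_\rho)=e^+(\rho)-\dim_\R P$, which is constant.

Choose $\lambda$ as in Lemma~\ref{lem:linear}. The sums of the negative eigenspaces of $q_\rho-\lambda p_\rho$ have constant dimension, so they form a continuous equivariant subbundle of $\mathcal R\times C^2$. Approximate the family of orthogonal projections onto it by a smooth family of symmetric endomorphisms on $\mathcal M$, and average over $T$. Near $\mathcal R$, the eigenspaces with eigenvalue close to $1$ form a smooth equivariant bundle $\mathcal N$. If the approximation is close enough, then $q_\rho-\lambda p_\rho$ is negative definite on $\mathcal N_\rho$ for every $\rho\in\mathcal R$. By Proposition~\ref{prop:limit}, both $q_\rho$ and $p_\rho$ vanish on every limit direction. This proves (i).

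At $\varphi$, the space $C^2$, the subspace $\mathcal N_\varphi$, and the two forms all split according to $\g_\varphi=\R\oplus\C_\varphi$. In each summand, the codimension of $\mathcal N_\varphi$ is at least the value of $e$ on that summand. The totals agree, so equality holds in both. We compute each value using~\eqref{eq:e} and subtracting the relevant part of $P$.

For the real summand, $H^1(W;\R)=0$ implies that $b_1(W,\partial W)=\ell$ and that the nullity is $b_1(\partial W)=2g$. So the codimension is
\[
(N+\ell)-\ell+2g+b^+(W)-\dim P_\R=N+2g.
\]
For the other summand, the boundary is acyclic and the nullity is zero. By~\eqref{eq:index}, the complex codimension is
\[
(N+\ell)-\dim_\C H^1(W;\C_\varphi)+b^+_\varphi(W)-b^+_\varphi(V)=N+\ell-k.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:ineq}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
We must show that the integer $k$ of Proposition~\ref{prop:bundle} is at most zero. Suppose that $k>0$. Let $\bar s$ be the section of $\mathcal E=(\mathcal U\times C^2)/\mathcal N$ induced by $s$.

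After shrinking $\mathcal U$, the zero set of $\bar s$ is exactly $\mathcal R$. Otherwise there would be a sequence $x_j\to\rho\in\mathcal R$ with $0\neq s(x_j)\in\mathcal N_{x_j}$, and a subsequence would give a limit direction in $\mathcal N_\rho$. By Lemma~\ref{lem:free} and~\eqref{eq:tangent}, we may also assume that $T$ acts freely on $\mathcal U$ away from its fixed set. The only fixed zero of $\bar s$ is $\varphi$.

A $T$-fixed tangent vector $v$ at $\varphi$ is a real $1$-cochain on $A$ that vanishes on the maximal tree, and $ds_\varphi(v)$ is its coboundary. Since $H^1(W;\R)=0$, this coboundary is nonzero when $v\neq0$. It is then a positive multiple of a limit direction, so it does not lie in $\mathcal N_\varphi$. Thus $d\bar s_\varphi$ is injective on fixed vectors. By~\eqref{eq:tangent} and Proposition~\ref{prop:bundle}(ii), it is the sum of an isomorphism of $\R^{N+2g}$ and a complex linear map $\C^{N+\ell}\to\C^{N+\ell-k}$.

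Choose an equivariant chart and an equivariant trivialisation of $\mathcal E$ near $\varphi$. Add to $\bar s$ a complex linear map of the $\C^{N+\ell}$ coordinate, multiplied by an invariant cut-off function, so that the derivative at $\varphi$ becomes surjective. This does not alter $\bar s$ on the fixed set, and the zero set remains compact. The section is now transverse to zero near $\varphi$, and its remaining zeros lie in a compact subset of the free part of $\mathcal U$. Over the free part, equivariant sections are sections of a vector bundle on the quotient manifold. So a further compactly supported equivariant perturbation makes the section transverse to zero everywhere.

Its zero set is a closed smooth manifold of dimension $2k$. The circle acts freely on it except at $\varphi$, where the tangent representation is $\C^k$. Remove an invariant open ball about $\varphi$ and divide by $T$. We obtain a compact manifold with boundary $\CP^{k-1}$, over which the Hopf circle bundle extends. If $u$ is the mod $2$ Euler class of this bundle, it follows that $u^{k-1}$ evaluates to zero on $\CP^{k-1}$. But it evaluates to one. This contradiction shows that $k\leq0$.
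\end{proof}

\begin{thebibliography}{FMN{\etalchar{+}}21}
\providecommand{\etalchar}[1]{$^{#1}$}

\bibitem[AJOT13]{AJOT} T.~Abe, I.~D. Jong, Y.~Omae, and M.~Takeuchi, \emph{Annulus twist and diffeomorphic $4$-manifolds}, Math. Proc. Cambridge Philos. Soc. \textbf{155} (2013), 219--235.

\bibitem[BCR98]{BCR} J.~Bochnak, M.~Coste, and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[BJ17]{BJ} D.~Borisov and D.~Joyce, \emph{Virtual fundamental classes for moduli spaces of sheaves on Calabi--Yau four-folds}, Geom. Topol. \textbf{21} (2017), 3231--3311.

\bibitem[Boy86]{Boy} S.~Boyer, \emph{Simply-connected $4$-manifolds with a given boundary}, Trans. Amer. Math. Soc. \textbf{298} (1986), 331--357.

\bibitem[CG78]{CG} A.~Casson and C.~McA. Gordon, \emph{On slice knots in dimension three}, Proc. Sympos. Pure Math. \textbf{32}, Part 2, Amer. Math. Soc., 1978, 39--53.

\bibitem[Cha08]{Cha} J.~C. Cha, \emph{Topological minimal genus and $L^2$-signatures}, Algebr. Geom. Topol. \textbf{8} (2008), 885--909.

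\bibitem[CL04]{CL} J.~C. Cha and C.~Livingston, \emph{Knot signature functions are independent}, Proc. Amer. Math. Soc. \textbf{132} (2004), 2809--2816.

\bibitem[CN20]{CN} A.~Conway and M.~Nagel, \emph{Stably slice disks of links}, J. Topol. \textbf{13} (2020), 1261--1301.

\bibitem[CNT20]{CNT} A.~Conway, M.~Nagel, and E.~Toffoli, \emph{Multivariable signatures, genus bounds, and $0.5$-solvable cobordisms}, Michigan Math. J. \textbf{69} (2020), 381--427.

\bibitem[CR16]{CR} T.~D. Cochran and A.~Ray, \emph{Shake slice and shake concordant knots}, J. Topol. \textbf{9} (2016), 861--888.

\bibitem[FMN$^+$21]{FMN} P.~Feller, A.~N. Miller, M.~Nagel, P.~Orson, M.~Powell, and A.~Ray, \emph{Embedding spheres in knot traces}, Compos. Math. \textbf{157} (2021), 2242--2279.

\bibitem[FS85]{FS} R.~Fintushel and R.~Stern, \emph{Pseudofree orbifolds}, Ann. of Math. \textbf{122} (1985), 335--364.

\bibitem[Gil82]{Gil} P.~Gilmer, \emph{On the slice genus of knots}, Invent. Math. \textbf{66} (1982), 191--197.

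\bibitem[Gol84]{Gol} W.~Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. \textbf{54} (1984), 200--225.

\bibitem[LM]{KI} C.~Livingston and A.~H. Moore, \emph{KnotInfo: Table of knot invariants}.

\bibitem[McC19]{McC} D.~McCoy, \emph{Null-homologous twisting and the algebraic genus}, arXiv:1908.04043.

\bibitem[MP18]{MP} A.~N. Miller and L.~Piccirillo, \emph{Knot traces and concordance}, J. Topol. \textbf{11} (2018), 201--220.

\bibitem[OT23]{OT} J.~Oh and R.~P. Thomas, \emph{Counting sheaves on Calabi--Yau $4$-folds, I}, Duke Math. J. \textbf{172} (2023), 1333--1409.

\bibitem[Pic20]{Pic} L.~Piccirillo, \emph{The Conway knot is not slice}, Ann. of Math. \textbf{191} (2020), 581--591.

\bibitem[Tri69]{Tri} A.~G. Tristram, \emph{Some cobordism invariants for links}, Proc. Cambridge Philos. Soc. \textbf{66} (1969), 251--264.

\bibitem[vE53]{vE} W.~T. van Est, \emph{Group cohomology and Lie algebra cohomology in Lie groups, I, II}, Indag. Math. \textbf{15} (1953), 484--504.

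\bibitem[Wal99]{Wall} C.~T.~C. Wall, \emph{Surgery on compact manifolds}, second edition, Amer. Math. Soc., 1999.

\end{thebibliography}
\end{document}
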